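\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\rv}{\mathrm{v}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[A short proof of the codimension $4$ theorem]
{Limits with Bounded Ricci Curvature:\\ a Short Proof of the Codimension $4$ Theorem}
\author{Claude}
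\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Cheeger and Naber that a noncollapsed
limit of $n$-manifolds with bounded Ricci curvature is regular off a closed set
of Hausdorff and Minkowski codimension $4$. Their proof rests on a
transformation theorem, which controls all $n-2$ components of a harmonic
splitting map at every scale along most level sets. We show that $n-3$
components can be controlled by an elementary covering argument, and that $n-3$
are enough if one works with the largest cone angle that can occur. A degree
argument then finishes the proof. Neither a transformation theorem nor
quantitative stratification is used.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $(M^n_j,g_j,p_j)$ be complete pointed Riemannian manifolds with
\begin{equation}\label{e:hyp}
|\Ric_{M_j}|\le n-1\,,\qquad \Vol(B_1(p_j))\ge \rv>0\,,
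\end{equation}
which converge in the pointed Gromov--Hausdorff sense,
\begin{equation}\label{e:limit}
(M^n_j,d_j,p_j)\longrightarrow (X,d,p)\,.
\end{equation}
Our subject is the size of the singular set $\cS\subset X$, whose points are
those with a tangent cone different from $\R^n$.

For Einstein metrics with curvature bounded in $L^{n/2}$, the singularities are
isolated orbifold points \cite{A89,BKN,T90}. With no such bound, Anderson's
$\epsilon$-regularity theorem \cite{A90} and the structure theory of Cheeger and
Colding \cite{CC96,CC97} show that $\cS$ is closed and has codimension at least
$2$. Codimension $4$ was obtained under integral curvature bounds and in the
K\"ahler case in \cite{CCT,Ch03}. The general conjecture was settled by Cheeger
and Naber. Below, $T_r(A)$ is the $r$-neighborhood of $A$, and $\Vol$ is
$n$-dimensional Hausdorff measure.

\begin{theorem}[\cite{CN15}]\label{t:main}
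Assume \eqref{e:hyp} and \eqref{e:limit}. Then $\cS$ is closed, $X\setminus\cS$
is a $C^{1,\alpha}$ Riemannian manifold, and
\[
\dim\cS\le n-4\,,
\]
both in the Hausdorff sense and, on bounded sets, in the upper Minkowski sense.
More precisely, for $R\ge1$ and $0<r,\eta<1$,
\begin{equation}\label{e:mink}
\Vol\big(T_r(\cS\cap B_R(p))\big)\le C(n,\rv,R,\eta)\,r^{4-\eta}\,.
\end{equation}
\end{theorem}

This result underlies the $L^2$ curvature bound of \cite{JN}, and it has been
extended to singular spaces and to Ricci flow in \cite{B17,B20}. The purpose of
this note is to give a simpler proof of it. The only external inputs are the
results of \cite{A90,Co,CC96,CC97} and two classical inequalities, all of which
are stated in Section \ref{s:background}. Section \ref{s:slicing} contains the
one estimate that we need. In Section \ref{s:codim4} we deduce the Hausdorff
bound, and in Section \ref{s:mink} the Minkowski bound.

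For $n\le3$, the bounds \eqref{e:hyp} control the sectional curvature, and $\cS$
is empty by Cheeger--Gromov compactness. From now on, $n\ge4$.

\subsection{Outline of the proof of Theorem \ref{t:main}}\label{ss:outline}

Write $S^1_\beta$ for the circle of length $\beta$, and put
\[
C_\beta=\R^{n-2}\times C(S^1_\beta)\,.
\]
The difficulty is to show that $C_\beta$, with $\beta<2\pi$, is not a limit of
manifolds with $|\Ric_{M_j}|\to0$. As in \cite{CCT,CN15}, we approximate the
projection $C_\beta\to\R^{n-2}$ by harmonic maps of the following kind, and we
study their level sets, or \emph{slices}.

\begin{definition}\label{d:splitting}
A harmonic map $u:B_r(x)\to\R^m$ is \emph{$\delta$-splitting} if, for all $a,b$,
\[
\fint_{B_r(x)}\big|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}\big|\le\delta\,,
\qquad
r^2\fint_{B_r(x)}|\nabla^2u|^2\le\delta^2\,.
\]
\end{definition}

The Slicing theorem of \cite{CN15} says that every ball centered on a typical
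slice almost splits off $\R^{n-2}$. Its proof requires estimates for the
distributional Laplacians of $|du^1\wedge\cdots\wedge du^\ell|$ and the
Transformation theorem, which is the longest and hardest argument of that paper.
We ask for one direction less.

\begin{theorem}[Weak slicing theorem]\label{t:slicing}
There exist $\delta_0(n),C(n)>0$ with the following property. Suppose that
$\Ric_{M^n}\ge-(n-1)$ and that $u:B_4(p)\to\R^{n-2}$ is $\delta$-splitting,
with $0<\delta\le\delta_0$. Then there is a set $E\subset\R^{n-2}$ of outer
measure at most $C\delta$ such that, for each $x\in B_2(p)$ with $u(x)\notin E$
and each $0<r\le1$, there is a linear map $A:\R^{n-2}\to\R^{n-3}$ for which
\[
A\circ u:B_r(x)\to\R^{n-3}
\]
is $C\sqrt\delta$-splitting.
\end{theorem}

The reason that this is easy is the following. Let
$\lambda_1\le\dots\le\lambda_{n-2}$ be the singular values of $du$ on $B_r(x)$,
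in the $L^2$ sense. The image of the half ball has measure at most
$Cr^{n-2}\lambda_1\cdots\lambda_{n-2}$. To split all $n-2$ directions, the
Hessian must be small compared with $\lambda_1$, whereas to split $n-3$ of them
it need only be small compared with $\lambda_2$. Now
\begin{equation}\label{e:key}
\lambda_1\lambda_2\cdots\lambda_{n-2}\le C\lambda_2^2\,.
\end{equation}
So on a ball where the weaker condition first fails, $\int|\nabla^2u|^2$
dominates the measure of the image. A Vitali covering does the rest.

The missing direction is recovered from the geometry. If some $C_\beta$ with
$\beta<2\pi$ is a limit, then by Anderson's theorem there is a largest such
angle, and we let $C_*$ be the corresponding cone. Volume comparison shows that,
along a sequence converging to $C_*$, the only blow up limits that split off
$\R^{n-3}$ are $\R^n$ and $C_*$ itself. Thus every ball centered on a good slice
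looks like a ball in one of these two spaces. In particular, near the slice there
is a well defined direction leading away from the apparent axis. Flowing in this
direction pushes the whole slice into the region where $M_j$ is close to the
smooth part of $C_*$. This is impossible, because the slice is a compact surface
whose boundary winds once around the axis.

\subsection{Relation to earlier work}

The closest work is \cite{CN15}. From it we take the plan of finding a slice
along which all balls almost split, the idea of doing so by estimating the image
of a Vitali family of bad balls, and the bordism argument that excludes
$\R^{n-3}\times C(\RP^2)$. None of its results is assumed. Transformation and
slicing theorems have since been developed in \cite{CJN,BNS,HH,BPS}, and we use
none of these either. They give more than Theorem \ref{t:slicing} does, and we do
not reprove them.

Blowing up at the scale where volume is first lost goes back to \cite{A90}.
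Passing to a singular cone of extremal density is a familiar device in
regularity theory. Our vector field is built as in the critical point theory of
Grove and Shiohama \cite{GS}. The argument of Section \ref{s:mink} replaces the
quantitative stratification of \cite{CN13}; it is a form of Furstenberg's
principle that Hausdorff dimension bounds for all blow ups control covering
numbers, for which see \cite[Chapter 5]{F}. What appears to be new is the use of
\eqref{e:key}, and its combination with the extremal angle and the deformation of
the slice.

\section{Background and Preliminaries}\label{s:background}

All approximating manifolds are smooth, complete and without boundary. We write
$\omega_n$ for the volume of the unit ball in $\R^n$.

\subsection{Limit spaces and their stratification}

Let $\cM(\rv)$ be the class of pointed spaces $(X,p)$ that arise as in
\eqref{e:hyp} and \eqref{e:limit}. It is sequentially compact, by Gromov's
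theorem and a diagonal argument. Volumes of balls are continuous under
convergence in $\cM(\rv)$; see \cite{Co} and \cite[Theorem 5.9]{CC97}. Hence the
Bishop--Gromov inequality holds in $X$, the density
\[
\Theta(x)=\lim_{r\to0}\frac{\Vol(B_r(x))}{\omega_nr^n}\le1
\]
exists, and
\begin{equation}\label{e:lsc}
\Theta(x)\le\liminf\Theta(x_i)\qquad\text{if }(X_i,x_i)\to(X,x)\text{ in }\cM(\rv)\,.
\end{equation}

Let $\cL$ be the class of those limit spaces $X$ which can be approximated with
$\sup|\Ric_{M_j}|\to0$ and which satisfy
\[
\nu(X):=\lim_{r\to\infty}\frac{\Vol(B_r(x))}{\omega_nr^n}>0\,.
\]
When we write $M_j\to X$ with $X\in\cL$, it is understood that
$\sup|\Ric_{M_j}|\to0$. For $X\in\cL$ and any $x\in X$, the ratio
$\Vol(B_r(x))/\omega_nr^n$ decreases from $\Theta(x)$ to $\nu(X)$. A tangent cone
$X_x$ of any space in $\cM(\rv)$ belongs to $\cL$, and $\nu(X_x)=\Theta(x)$. We
say that $X$ \emph{splits off $\R^m$} if it is isometric to a product
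$\R^m\times Y$.

\begin{theorem}[Cheeger--Colding \cite{CC96,CC97}]\label{t:CC}
\leavevmode
\begin{enumerate}
\item If $\R^m\times Y\in\cL$ and $Y$ contains a line, then $Y$ splits off that
line.
\item If $X\in\cL$ and $\Theta(x)=\nu(X)$, then $X$ is a metric cone with vertex
$x$. In particular, tangent cones are metric cones.
\item For $(X,p)\in\cM(\rv)$, the set $\cS^k$ of points at which no tangent cone
splits off $\R^{k+1}$ has Hausdorff dimension at most $k$.
\end{enumerate}
\end{theorem}

\subsection{\texorpdfstring{$\epsilon$}{Epsilon}-Regularity}

\begin{theorem}[Anderson \cite{A90}; see {\cite[Section 7]{CC97}}]\label{t:anderson}
There is $\epsilon_0(n)>0$ such that the following hold under \eqref{e:hyp} and
\eqref{e:limit}.
\begin{enumerate}
\item We have $\Theta=1$ on $\cR=X\setminus\cS$, and $\Theta\le1-\epsilon_0$ on
$\cS$.
\item The set $\cR$ is open and carries a $C^{1,\alpha}$ Riemannian metric $g$
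which locally induces $d$. If $\sup|\Ric_{M_j}|\to0$, then $g$ is smooth and Ricci
flat.
\item For open $\Omega\Subset\cR$ and large $j$, there are $C^2$ embeddings
$\phi_j:\Omega\to M_j$ with $\phi_j^*g_j\to g$ in $C^{1,\alpha}$. Points
$y_j\in M_j$ converge to $y\in\Omega$ if and only if $y_j\in\phi_j(\Omega)$ for
large $j$ and $\phi_j^{-1}(y_j)\to y$.
\end{enumerate}
\end{theorem}

\subsection{Splitting maps}

Suppose that $\Ric_{M^n}\ge-(n-1)$ and $r\le4$. We will use the Poincar\'e
inequality
\begin{equation}\label{e:poincare}
\fint_{B_r(x)}\Big|f-\fint_{B_r(x)}f\Big|\le C(n)\,r\fint_{B_r(x)}|\nabla f|\,,
\end{equation}
and, for harmonic $f$, the mean value inequality
\begin{equation}\label{e:mvi}
\sup_{B_{r/2}(x)}|\nabla f|^2\le C(n)\fint_{B_r(x)}|\nabla f|^2\,.
\end{equation}
The second holds because $\Delta|\nabla f|^2\ge-2(n-1)|\nabla f|^2$. See \cite{Bu}
and \cite[Chapter 5]{SC}. By volume comparison, a $\delta$-splitting map on
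$B_r(x)$ restricts to a $C(n)\delta$-splitting map on every ball
$B_s(y)\subset B_r(x)$ with $s\ge r/10$.

\begin{theorem}[Cheeger--Colding \cite{CC96}; see also \cite{Ch01,CCT}]\label{t:maps}
Let $(M_j,p_j)\to(X,p)$ with $X\in\cL$.
\begin{enumerate}
\item If $X=\R^m\times Y$, then for every $R$ there are $\delta_j$-splitting maps
$u_j:B_R(p_j)\to\R^m$, with $\delta_j\to0$, which converge uniformly to the
projection onto $\R^m$.
\item If for every $R$ there are $\delta_j$-splitting maps $B_R(p_j)\to\R^m$ with
$\delta_j\to0$, then $X$ splits off $\R^m$.
\end{enumerate}
\end{theorem}

A bound on $|\nabla u|$ is often included in Definition \ref{d:splitting}. By
\eqref{e:mvi} such a bound holds on the half ball, so Theorem \ref{t:maps} is
unaffected.

\subsection{Examples}

\begin{example}
Smoothing the tip of $C(S^1_\beta)$ exhibits every $C_\beta$, $\beta<2\pi$, as a
limit of manifolds with nonnegative curvature. So the upper Ricci bound is
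essential. It enters our proof only through Theorem \ref{t:anderson}.
\end{example}

\begin{example}
The product of $\R^{n-4}$ with the Eguchi--Hanson space is Ricci flat and has
$\R^{n-4}\times(\R^4/\pm1)$ as its blow down. So the codimension in Theorem
\ref{t:main} is sharp.
\end{example}

\section{Proof of the Weak Slicing Theorem}\label{s:slicing}

In this section, $C$ denotes constants that depend only on $n$, and $|\cdot|$
denotes Lebesgue outer measure on $\R^{n-2}$. Let $u$ be as in Theorem
\ref{t:slicing}. For $x\in B_2(p)$ and $r\le1$, consider the quadratic form
\[
Q_{x,r}(a)=\fint_{B_r(x)}|\nabla(a\cdot u)|^2\,,\qquad a\in\R^{n-2}\,.
\]
Let $e_1,\dots,e_{n-2}$ be orthonormal eigenvectors of $Q_{x,r}$, with eigenvalues
$\lambda_1^2\le\dots\le\lambda_{n-2}^2$, where $\lambda_i\ge0$. We put
$\lambda(x,r)=\lambda_2$, and we call $B_r(x)$ \emph{good} if
\begin{equation}\label{e:good}
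r^2\fint_{B_r(x)}|\nabla^2u|^2<\delta\,\lambda(x,r)^2\,.
\end{equation}

\begin{lemma}\label{l:image}
For $x\in B_2(p)$ and $r\le1$, we have
$|u(B_{r/2}(x))|\le Cr^{n-2}\lambda(x,r)^2$.
\end{lemma}

\begin{proof}
By \eqref{e:mvi}, $|\nabla(e_i\cdot u)|\le C\lambda_i$ on $B_{r/2}(x)$. So
$u(B_{r/2}(x))$ lies in a box with sides $Cr\lambda_1,\dots,Cr\lambda_{n-2}$. Also
by \eqref{e:mvi}, $|\nabla u|\le C$ on $B_3(p)$, so every $\lambda_i$ is at most
$C$. Since $\lambda_1\le\lambda_2$, this gives \eqref{e:key} and the lemma.
\end{proof}

\begin{lemma}\label{l:good}
If $B_r(x)$ is good and $\delta\le\delta_0(n)$, then:
\begin{enumerate}
\item The functions $w^i=\lambda_i^{-1}e_i\cdot u$, $2\le i\le n-2$, form a
$C\sqrt\delta$-splitting map $w:B_r(x)\to\R^{n-3}$.
\item $\lambda(x,r)\le2\lambda(x,r/10)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:good}, $\lambda_2>0$, and the harmonic functions $w^i$ satisfy
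\[
\fint_{B_r(x)}\langle\nabla w^i,\nabla w^k\rangle=\delta^{ik}\,,\qquad
r^2\fint_{B_r(x)}|\nabla^2w|^2<\delta\,.
\]
From \eqref{e:poincare} and the Cauchy--Schwarz inequality we get
\[
\fint_{B_r(x)}\big|\langle\nabla w^i,\nabla w^k\rangle-\delta^{ik}\big|
\le Cr\fint_{B_r(x)}|\nabla^2w|\,|\nabla w|\le C\sqrt\delta\,,
\]
which proves (1). With a larger $C$, the same bound holds for the average over
$B_{r/10}(x)$. Therefore, for $a$ in the span of $e_2,\dots,e_{n-2}$,
\[
Q_{x,r/10}(a)\ge(1-C\sqrt\delta)\,Q_{x,r}(a)\ge\tfrac14\lambda(x,r)^2|a|^2\,.
\]
This span has codimension one, so (2) follows from the min-max principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:slicing}]
For $x\in B_2(p)$, the map $u$ is $C\delta$-splitting on $B_1(x)$. So
$\lambda(x,1)\ge1/2$, the left side of \eqref{e:good} with $r=1$ is at most
$C\delta^2$, and $B_1(x)$ is good if $\delta_0$ is small.

Let $\cB$ be the set of $x\in B_2(p)$ for which one of the balls $B_{10^{-i}}(x)$,
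$i\ge1$, is not good, and put $E=u(\cB)$. If $x\in B_2(p)$ and $u(x)\notin E$, then
Lemma \ref{l:good}(1) provides the required map for the radii $10^{-i}$, $i\ge0$.
Restriction provides it for all other radii. It remains to estimate $|E|$.

For $x\in\cB$, let $r=r_x$ be the largest radius of the form $10^{-i}$ for which
$B_r(x)$ is not good. Then $10r\le1$ and $B_{10r}(x)$ is good. We apply in turn
Lemma \ref{l:image}, Lemma \ref{l:good}(2), the failure of \eqref{e:good}, and the
volume bound $r^n\Vol(B_4(p))\le C\,\Vol(B_r(x))$:
\begin{align*}
|u(B_{5r}(x))|&\le Cr^{n-2}\lambda(x,10r)^2\le Cr^{n-2}\lambda(x,r)^2\\
&\le\frac{Cr^n}{\delta}\fint_{B_r(x)}|\nabla^2u|^2
\le\frac{C}{\delta\,\Vol(B_4(p))}\int_{B_r(x)}|\nabla^2u|^2\,.
\end{align*}
By Vitali's lemma, there is a countable disjoint family of the balls $B_{r_x}(x)$
such that the corresponding balls $B_{5r_x}(x)$ cover $\cB$. Summing over this
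family gives
\[
|E|\le\frac C\delta\fint_{B_4(p)}|\nabla^2u|^2\le C\delta\,.\qedhere
\]
\end{proof}

\section{Codimension \texorpdfstring{$4$}{4} Regularity of Limit Spaces}\label{s:codim4}

The main step of this section is the following.

\begin{theorem}\label{t:codim2}
If $0<\beta<2\pi$, then $C_\beta\notin\cL$.
\end{theorem}

Subsection \ref{ss:reduction} is independent of Theorem \ref{t:codim2}, and it
reduces the Hausdorff estimate to that theorem. Subsections
\ref{ss:angle}--\ref{ss:codim2} contain the proof of Theorem \ref{t:codim2}.

\subsection{Reduction to codimension \texorpdfstring{$2$}{2} singularities}\label{ss:reduction}

By a \emph{model cone} we mean a space $X=\R^m\times C(Z)\in\cL$, with $m\geq 1$,
whose singular set is exactly the axis $\R^m\times\{\text{vertex}\}$. By Theorem
\ref{t:anderson}(2), $Z$ is then a closed smooth manifold of dimension $n-m-1$.
The regular set has coordinates $(z,\rho,\zeta)\in\R^m\times(0,\infty)\times Z$
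and the Ricci flat metric $dz^2+d\rho^2+\rho^2g_Z$. Thus $\rho$ is the distance to
the axis. We let $o$ be the point $z=0$, $\rho=0$.

Given $(M_j,p_j)\to(X,o)$, we fix
\[
\Omega=B_5(o)\cap\{\rho>1/4\}\,,
\]
embeddings $\phi_j:\Omega\to M_j$ as in Theorem \ref{t:anderson}(3), and
$\delta_j$-splitting maps $u_j:B_4(p_j)\to\R^m$ converging to $z$ as in Theorem
\ref{t:maps}(1).

\begin{lemma}\label{l:slice}
Let $s_j\to0$ be regular values of $u_j$. For large $j$, the set
$u_j^{-1}(s_j)\cap B_2(p_j)$ contains a compact manifold $\Sigma_j$ of dimension
$n-m$ such that $\partial\Sigma_j\subset\phi_j(\Omega\cap\{\rho=1\})$ and
$\zeta\circ\phi_j^{-1}:\partial\Sigma_j\to Z$ is a diffeomorphism.
\end{lemma}

\begin{proof}
Consider the compact set
\[
\Sigma_j=\big(u_j^{-1}(s_j)\cap\overline{B_{3/2}(p_j)}\big)
\setminus\phi_j(\Omega\cap\{\rho>1\})\,.
\]
Any limit of points of $\Sigma_j$ has $z=0$ and $\rho\le1$. So
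$\Sigma_j\subset B_{5/4}(p_j)$ for large $j$, and away from
$\phi_j(\Omega\cap\{\rho=1\})$ the set $\Sigma_j$ is open in the manifold
$u_j^{-1}(s_j)$.

The maps $u_j\circ\phi_j$ are harmonic for metrics that converge in
$C^{1,\alpha}$. By elliptic estimates, they converge to $z$ in $C^1$ on
$\{|z|\le2,\ 3/4\le\rho\le5/4\}$. By the implicit function theorem, their
$s_j$-level sets in this region are $C^1$ graphs $z=h_j(\rho,\zeta)$ over
$[3/4,5/4]\times Z$, with $h_j\to0$. The part of such a graph that corresponds to
$\Sigma_j$ is $\{\rho\le1\}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:reduction}
Suppose that $X\in\cL$ splits off $\R^{n-3}$ and is not $\R^n$. Then there are
spaces $X=X_0,X_1,\dots,X_\ell$, each a tangent cone of the one before, such that
$X_\ell=C_\beta$ for some $\beta<2\pi$.
\end{lemma}

\begin{proof}
If $X$ had no singular point, it would be the product of $\R^{n-3}$ with a Ricci
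flat $3$-manifold, and hence flat. A complete flat manifold with Euclidean volume
growth is $\R^n$. So $X$ has a singular point.

A tangent cone at this point has the form $\R^m\times C(Z)$, with $m=n-3$, and its
axis consists of singular points. If it has a singular point off the axis, pass to
a tangent cone there. The ray from the axis through that point becomes a line, so
by Theorem \ref{t:CC} the new cone has the same form with $m+1$ in place of $m$.
After finitely many steps we reach a model cone $\R^m\times C(Z)$ with
$\dim Z\le2$.

The manifold $Z$ is connected. Otherwise $C(Z)$ would contain a line through its
vertex, and by Theorem \ref{t:CC}(1) the singular set would be larger than the
axis. If $\dim Z=0$, then $Z$ is a point. If $\dim Z=2$, then $Z$ has curvature
$1$, and it is not the unit sphere because the axis is singular; so $Z=\RP^2$.
Neither a point nor $\RP^2$ bounds a compact manifold, since a boundary has even
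Euler characteristic. But $Z$ does bound, by Lemma \ref{l:slice} and Sard's
theorem. Hence $Z=S^1_\beta$. Finally, $\beta/2\pi=\Theta(o)<1$.
\end{proof}

\subsection{The largest cone angle}\label{ss:angle}

From here through subsection \ref{ss:codim2}, we suppose that Theorem
\ref{t:codim2} is false. If $C_\beta\in\cL$ and $\beta<2\pi$, then
$\beta\le2\pi(1-\epsilon_0)$ by Theorem \ref{t:anderson}(1). By a diagonal
argument, the supremum $\beta_*<2\pi$ of these angles is attained. Put
\[
C_*=C_{\beta_*}\in\cL\,,\qquad\nu_*=\nu(C_*)=\beta_*/2\pi<1\,.
\]

\begin{proposition}\label{p:rigid}
If $X\in\cL$ splits off $\R^{n-3}$ and $\nu(X)\ge\nu_*$, then $X$ is isometric to
$\R^n$ or to $C_*$.
\end{proposition}

\begin{proof}
Suppose that $X$ is not $\R^n$. Take $X_0,\dots,X_\ell=C_\beta$ from Lemma
\ref{l:reduction}, where $X_{i+1}$ is a tangent cone of $X_i$ at $x_i$. Since
$\nu(X_i)\le\Theta(x_i)=\nu(X_{i+1})$, we have
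\[
\nu_*\le\nu(X_0)\le\dots\le\nu(X_\ell)=\beta/2\pi\le\nu_*\,.
\]
So equality holds throughout. By Theorem \ref{t:CC}(2), each $X_i$ with $i<\ell$
is a cone with vertex $x_i$, and is therefore isometric to $X_{i+1}$. Thus $X$ is
isometric to $X_\ell=C_*$.
\end{proof}

\subsection{A substitute for the distance to the axis}\label{ss:distance}

Fix $\theta$ with $\nu_*<\theta<1$. Isometries and dilations act transitively on
the complement of the axis of $C_*$. So we can fix $K>0$ such that, in $C_*$,
\begin{equation}\label{e:K}
\Vol(B_t(q))=\omega_nt^n\qquad\text{whenever }0<Kt\le2\rho(q)\,.
\end{equation}
In a complete manifold $M^n$, call a ball $B_t(q)$, $t>0$, \emph{deficient} if
$\Vol(B_t(q))\le\theta\omega_nt^n$. Define
\[
f(y)=\inf\{\,d(y,q)+Kt\ :\ B_t(q)\text{ is deficient}\,\}\,,
\]
with $f=\infty$ if no ball is deficient. Under rescaling of $M$, the function $f$
scales like distance.

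Suppose that $f$ is finite. Then it is $1$-Lipschitz. Since $M$ is smooth,
deficient balls with centers in a compact set have radii bounded away from zero.
It follows that $f>0$ and that the infimum is attained. It also follows that the
nonempty, locally bounded sets
\[
\Lambda(y)=\{\,\xi\in T_yM\ :\ |\xi|+Kt=f(y)\text{ for some deficient ball }
B_t(\exp_y\xi)\,\}
\]
form a closed subset of $TM$. For $\xi\in\Lambda(y)$, the geodesic
$\tau\mapsto\exp_y(\tau\xi)$, $0\le\tau\le1$, is minimizing. We call $y$
\emph{noncritical} if some unit vector $V\in T_yM$ satisfies
\begin{equation}\label{e:noncrit}
\langle V,\xi\rangle<-\tfrac12|\xi|\qquad\text{for all }\xi\in\Lambda(y)\,.
\end{equation}
This condition is scale invariant, and it forces $0\notin\Lambda(y)$.

\begin{lemma}\label{l:flow}
Let $N\subset M$ be a compact set of noncritical points. There is a smooth,
compactly supported vector field $V$ on $M$, with $|V|\le1$, such that
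\[
f(c(t))\ge f(c(0))+t/2
\]
for every integral curve $c:[0,t]\to N$ of $V$.
\end{lemma}

\begin{proof}
For $y\in N$, extend a vector satisfying \eqref{e:noncrit} to a smooth unit vector
field near $y$. Since $\Lambda$ is closed and locally bounded, \eqref{e:noncrit}
persists in a neighborhood of $y$. The condition is convex in $V$, so a partition
of unity gives a field $V$ with $|V|\le1$ that satisfies it on all of $N$.

Let $\tau\in(0,t)$ be a time at which the Lipschitz function $f\circ c$ is
differentiable. Choose $\xi\in\Lambda(c(\tau))$, and let $B_s(q)$ be the associated
deficient ball. By the first variation formula, as $h\downarrow0$,
\[
f(c(\tau-h))\le d(c(\tau-h),q)+Ks
\le f(c(\tau))+h\Big\langle V,\frac{\xi}{|\xi|}\Big\rangle+o(h)\,.
\]
Hence $(f\circ c)'(\tau)\ge1/2$, and we integrate.
\end{proof}

\begin{lemma}\label{l:converge}
Let $(M_j,y_j)\to(X,y)$ with $X\in\cL$.
\begin{enumerate}
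\item If $X=\R^n$, then $f(y_j)\to\infty$.
\item If $X=C_*$, then $f(y_j)\to\rho(y)$. If also $\rho(y)>0$, then $y_j$ is
noncritical for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a subsequence along which $f(y_j)$ is bounded, and any deficient balls
$B_{t_j}(q_j)$ that realize $f(y_j)$. Passing to a further subsequence, we may
assume that $q_j\to q\in X$ and $t_j\to t\ge0$. By the Bishop--Gromov inequality
and volume convergence,
\begin{equation}\label{e:deficient}
\Vol(B_s(q))\le\theta\omega_ns^n\qquad\text{for all }s>t\,.
\end{equation}
This cannot happen in $\R^n$, which proves (1).

Now let $X=C_*$. Let $y'$ be the point of the axis nearest to $y$, and choose
$y_j'\to y'$. Since $\nu_*<\theta$, for each fixed $s>0$ the ball $B_s(y_j')$ is
deficient for large $j$. Hence $\limsup f(y_j)\le\rho(y)$, and the first paragraph
applies to every subsequence. Comparing \eqref{e:deficient} with \eqref{e:K} gives
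$Kt\ge2\rho(q)$, so
\[
\rho(y)\ge\lim f(y_j)=d(y,q)+Kt\ge d(y,q)+2\rho(q)\ge\rho(y)+\rho(q)\,.
\]
Therefore $\rho(q)=0$ and $d(y,q)=\rho(y)$, that is, $q=y'$. As the subsequence and
the balls were arbitrary, we conclude that $f(y_j)\to\rho(y)$, and that $q_j\to y'$
for every choice of realizing balls.

Suppose that $\rho(y)>0$, and choose any $\xi_j\in\Lambda(y_j)$. The minimizing
geodesics $\exp_{y_j}(\tau\xi_j)$ converge uniformly to the unique minimizing
segment $\sigma$ from $y$ to $y'$. Near $y$, use the embeddings of Theorem
\ref{t:anderson}(3). The Christoffel symbols are uniformly bounded there, so the
geodesics are bounded in $C^2$ and converge in $C^1$ near $\tau=0$. Thus
$\xi_j\to\sigma'(0)\ne0$ for every choice of $\xi_j$. In other words, the sets
$\Lambda(y_j)$ shrink to a single nonzero vector. For large $j$, the vector
$V=-\xi_j/|\xi_j|$ then satisfies \eqref{e:noncrit}.
\end{proof}

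\subsection{Nonexistence of codimension \texorpdfstring{$2$}{2} singularities}\label{ss:codim2}

\begin{proof}[Proof of Theorem \ref{t:codim2}]
Let $(M_j,p_j)\to(C_*,o)$, and let $\Omega$, $\phi_j$ and
$u_j:B_4(p_j)\to\R^{n-2}$ be as in subsection \ref{ss:reduction}. The exceptional
sets $E_j$ of Theorem \ref{t:slicing} have outer measure tending to zero. By Sard's
theorem, we can therefore choose regular values $s_j\notin E_j$ of $u_j$ with
$s_j\to0$. Let $\Sigma_j\subset u_j^{-1}(s_j)\cap B_2(p_j)$ be the compact surface
given by Lemma \ref{l:slice}.

By Lemma \ref{l:converge}(2), the functions $f$ on $M_j$ converge to $\rho$,
uniformly on bounded sets. Consider the compact neighborhood of $\Sigma_j$,
\[
N_j=\{\,y\in M_j\ :\ d(y,\Sigma_j)\le2\min(1,f(y))\,\}\subset B_4(p_j)\,.
\]

\medskip
\noindent\textbf{Claim.} \emph{For large $j$, every point of $N_j$ is noncritical.}
\medskip

Suppose, after passing to a subsequence, that $y_j\in N_j$ fails to be noncritical
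for every $j$. We may assume that $y_j$ converges to a point of $C_*$. By Lemma
\ref{l:converge}(2), this point lies on the axis, and $r_j:=f(y_j)\to0$. Choose
$x_j\in\Sigma_j$ with $d(x_j,y_j)\le2r_j$.

Since $x_j$ converges to a point of the axis, $\Vol(B_1(x_j))\to\nu_*\omega_n$. The
Bishop--Gromov inequality then gives
\[
\Vol(B_t(x_j))\ge(\nu_*-o(1))\,\omega_nt^n\,,\qquad\text{uniformly for }t\le1\,.
\]
So along a subsequence,
\[
(M_j,r_j^{-1}d_j,x_j)\to(X,d,x)\,,\qquad X\in\cL\,,\quad\nu(X)\ge\nu_*\,,
\]
and $y_j\to y\in X$. Because $u_j(x_j)=s_j\notin E_j$, Theorem \ref{t:slicing}
provides $C\sqrt{\delta_j}$-splitting maps $B_{Rr_j}(x_j)\to\R^{n-3}$ for every $R$
and all large $j$. Definition \ref{d:splitting} is scale invariant, so $X$ splits
off $\R^{n-3}$ by Theorem \ref{t:maps}(2). By Proposition \ref{p:rigid}, $X$ is
$\R^n$ or $C_*$.

In the rescaled metrics, $f(y_j)=1$. So Lemma \ref{l:converge} excludes $X=\R^n$,
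and shows that $\rho(y)=1$ and that $y_j$ is noncritical for large $j$. This
contradiction proves the Claim.

\medskip

Fix a large $j$, and let $F_t$ be the flow of the vector field that Lemma
\ref{l:flow} associates to $N_j$. Let $y\in\Sigma_j$ and $0\le t\le1$. If the
trajectory of $y$ remains in $N_j$ up to time $t$, then
\begin{equation}\label{e:push}
d(F_t(y),\Sigma_j)\le t\,,\qquad f(F_t(y))\ge f(y)+t/2>t/2\,.
\end{equation}
These inequalities place $F_t(y)$ in the interior of $N_j$. Hence the trajectory
does not leave $N_j$ before time $1$, and \eqref{e:push} holds for all $t\in[0,1]$.

Since $f\to\rho$, for large $j$ we have $f\ge1/2$ on $\partial\Sigma_j$, and
\[
B_3(p_j)\cap\{f\ge1/2\}\subset\phi_j(\Omega)\,.
\]
By \eqref{e:push}, the set on the left contains $F_1(\Sigma_j)$, and it contains
$F_t(\partial\Sigma_j)$ for all $t\in[0,1]$. Thus we obtain a continuous map
\[
\zeta\circ\phi_j^{-1}\circ F_1:\Sigma_j\to S^1_{\beta_*}\,,
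\]
whose restriction to $\partial\Sigma_j$ is homotopic to the diffeomorphism
$\zeta\circ\phi_j^{-1}:\partial\Sigma_j\to S^1_{\beta_*}$. This restriction has odd
degree. That is impossible, because $[\partial\Sigma_j]=0$ in
$H_1(\Sigma_j;\mathbb Z/2)$.
\end{proof}

\subsection{Proof of the Hausdorff estimate of Theorem \ref{t:main}}\label{ss:hausdorff}

By Lemma \ref{l:reduction} and Theorem \ref{t:codim2}, the only space in $\cL$ that
splits off $\R^{n-3}$ is $\R^n$. Let $(X,p)\in\cM(\rv)$. If
$x\in X\setminus\cS^{n-4}$, then some tangent cone at $x$ splits off $\R^{n-3}$, and
so is $\R^n$. Hence $\Theta(x)=1$, and $x\notin\cS$ by Theorem \ref{t:anderson}(1).
Thus $\cS\subset\cS^{n-4}$, and Theorem \ref{t:CC}(3) shows that $\cS$ has Hausdorff
dimension at most $n-4$. The assertions that $\cS$ is closed and that its complement
is a $C^{1,\alpha}$ Riemannian manifold are contained in Theorem
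\ref{t:anderson}(2). \qed

\section{Minkowski Estimates}\label{s:mink}

The Hausdorff estimate holds throughout a compact class which is stable under
blowing up. This is enough to make it uniform. Fix $0<\eta<1$, and put
$\gamma=n-4+\eta$.

\begin{lemma}\label{l:cover}
There is $r_0(n,\rv,\eta)>0$ such that, for every $(X,x)\in\cM(\rv)$, the set
$\cS\cap\overline{B_1(x)}$ is covered by finitely many balls $B_{r_a}(y_a)$ with
$r_0\le r_a\le1/2$ and $\sum r_a^\gamma\le1$.
\end{lemma}

\begin{proof}
Otherwise there are $(X_i,x_i)\in\cM(\rv)$ with no such cover for $r_0=1/i$. We may
assume that $(X_i,x_i)\to(X,x)\in\cM(\rv)$. The set $\cS(X)\cap\overline{B_1(x)}$ is
compact, and by subsection \ref{ss:hausdorff} its $\gamma$-dimensional Hausdorff
measure is zero. So it is covered by finitely many open balls $B_{r_a}(y_a)$ with
$0<r_a\le1/2$ and $\sum r_a^\gamma\le1$.

Choose $y_{a,i}\in X_i$ with $y_{a,i}\to y_a$. By \eqref{e:lsc} and Theorem
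\ref{t:anderson}(1), a limit of singular points is singular. Hence the balls
$B_{r_a}(y_{a,i})$ cover $\cS(X_i)\cap\overline{B_1(x_i)}$ for large $i$. Their radii
do not depend on $i$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of the Minkowski estimate of Theorem \ref{t:main}]
By volume comparison, there is $\rv'(n,\rv,R)>0$ such that
$(X,s^{-1}d,x)\in\cM(\rv')$ for all $x\in B_{R+1}(p)$ and $0<s\le1$. Let
$r_0=r_0(n,\rv',\eta)$, and fix $0<r<1$.

Start with a cover of $\cS\cap B_R(p)$ by at most $C(n,R)$ balls of radius $1$, and
repeat the following step. Discard the balls that miss $\cS\cap B_R(p)$. Then replace
each remaining ball $B_s(x)$ with $s>r$ by the cover that Lemma \ref{l:cover} gives
when applied to $(X,s^{-1}d,x)$.

The sum of the $\gamma$-th powers of the radii never increases, and a ball that is
replaced gives way to balls of at most half its radius. So the process ends, with a
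cover of $\cS\cap B_R(p)$ whose radii all lie in $(r_0r,r]$. This cover has at most
$C(n,R)(r_0r)^{-\gamma}$ members. Since $\eta$ is arbitrary, the upper Minkowski
dimension of $\cS\cap B_R(p)$ is at most $n-4$.

Finally, the concentric balls of radius $2r$ cover $T_r(\cS\cap B_R(p))$, and each has
volume at most $C(n)r^n$. As $n-\gamma=4-\eta$, this proves \eqref{e:mink} and
completes the proof of Theorem \ref{t:main}.
\end{proof}

\end{document}
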